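# A cap set theorem for the symmetric group, and a barrier for matrix multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for large $n$, the multiplication tensor of $S_n$ has slice rank at most $e^{-n/600}\,n!$ over $\mathbb F_2$. This is optimal up to the constant in the exponent. It follows that large symmetric and alternating groups give no nontrivial bound on the matrix multiplication exponent $\omega$ in the Cohn–Umans framework. This was previously known only for constructions from three Young subgroups. Combined with known arguments for groups of Lie type, it shows that no family of nonabelian finite simple groups gives $\omega=2$ in this framework. We also improve the density bound in Roth's theorem for $S_n$ from $n^{-c\log n}$ to $e^{-n/600}$.

## 1. Introduction

Let $G$ be a finite group. A *multiplicative matching* in $G$ is a list of triples $(x_i,y_i,z_i)$ such that $x_iy_jz_h=1$ if and only if $i=j=h$. Let $M(G)$ be the largest size of such a list.

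For a field $\mathbb F$, let $\operatorname{sr}_{\mathbb F}(G)$ be the *slice rank* of the function $1_{xyz=1}$ on $G^3$. This is the least number of functions of the forms $f(x)g(y,z)$, $f(y)g(x,z)$ and $f(z)g(x,y)$ that sum to it. Tao's lemma ([Tao]; [BCCGNSU, Lemma 4.7]) gives
$$M(G)\le \operatorname{sr}_{\mathbb F}(G).$$

An *STPP construction* in $G$ is a family of triples of nonempty sets $A_i,B_i,C_i\subseteq G$ with the following *simultaneous triple product property*. Whenever $(a,b)\in A_i\times B_i$, $(b',c)\in B_j\times C_j$ and $(c',a')\in C_h\times A_h$,
$$(ab^{-1})(b'c^{-1})(c'a'^{-1})=1\iff i=j=h,\ a=a',\ b=b',\ c=c'.$$
For a single triple this is the *triple product property* (TPP). By [CU, CKSU], every STPP construction satisfies
$$\sum_i(|A_i||B_i||C_i|)^{t/3}\le\sum_{\chi\in\operatorname{Irr}(G)}\chi(1)^t \tag{1}$$
at $t=\omega$. One bounds $\omega$ by finding values of $t$ at which (1) fails. We measure the size of a construction by
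$$W=\sum_i(|A_i||B_i||C_i|)^{2/3}.$$

### Previous results

Blasiak, Church, Cohn, Grochow, Naslund, Sawin and Umans [BCCGNSU] extended the cap set method of [CLP, EG] to show that abelian groups of bounded exponent cannot give $\omega=2$ through (1). Petrov [Pet], Sawin [Saw] and Blasiak, Church, Cohn, Grochow and Umans [BCCGU] carried the method to many nilpotent groups and to powers of a fixed group. Blasiak, Cohn, Grochow, Pratt and Umans [BCGPU] used quasirandomness to rule out TPP constructions in groups of Lie type.

Symmetric groups have been candidates since the original paper [CU], which found TPP triples in $S_n$ with $W=(n!)^{1-o(1)}$. The best upper bounds known to us are the following.

* **Young subgroups.** For large $n$, three Young subgroups of $S_n$ give no nontrivial bound on $\omega$ [BCCGU]. That paper leaves general constructions open, and notes that its argument already breaks for a product of two symmetric groups.
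* **Arbitrary subsets.** Theorem 3.2 of [BCGPU] gives $W=O(n^{-1/3})\,n!$ for a TPP triple in $S_n$. Since $S_n$ has $e^{\Theta(\sqrt n)}$ conjugacy classes, this saving is too small to exclude $\omega=2$.
* **Roth's theorem.** Keevash and Lifshitz [KL], improving on Sanders [San], proved that a subset of $S_n$ with no nontrivial solution of $xz=y^2$ has density at most $n^{-c\log n}$. The pattern $(x,xg,xg^2)$, studied recently in [Sab], is a different problem: it is translation invariant, so one can pass to subgroups.

### New results

**Theorem 1.**

(a) For all sufficiently large $n$ and $G\in\{S_n,\mathrm{Alt}_n\}$,
$$M(G)\le \operatorname{sr}_{\mathbb F_2}(G)\le e^{-n/600}|G|.$$

(b) For every prime $p$ there is $c_p>0$ such that $\operatorname{sr}_{\mathbb F_p}(S_n)\le e^{-c_pn}\,n!$ for all sufficiently large $n$.

Known constructions give $M(S_n)\ge(2e^{-2}-o(1))^n\,n!$ (Section 7). So $M(S_n)$, and the slice rank in each fixed positive characteristic, are both $e^{-\Theta(n)}\,n!$.

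**Theorem 2.** There are absolute constants $n_0$ and $\varepsilon>0$ with the following properties.

(a) If $n\ge n_0$, every STPP construction in $G\in\{S_n,\mathrm{Alt}_n\}$ has $W\le e^{-n/600}|G|$.

(b) Let $G$ be a direct product of one or more symmetric or alternating groups, each of degree at least $n_0$. Then every STPP construction in $G$ satisfies (1) for all $t\ge2$. So it gives no bound on $\omega$ at all.

(c) Let $G$ be any direct product of groups $S_m$ $(m\ge2)$ and $\mathrm{Alt}_m$ $(m\ge4)$, or any nonabelian finite simple group. Then every STPP construction in $G$ satisfies (1) for all $t\in[2,2+\varepsilon]$. So it cannot give $\omega<2+\varepsilon$.

**Theorem 3.** For sufficiently large $n$, every $A\subseteq S_n$ with $|A|>e^{-n/600}\,n!$ contains $x,y,z$, not all equal, with $xz=y^2$.

### The method

We use the key idea of [BCCGNSU], quantitative instability. One assigns degrees to a basis of the group algebra so that three basis elements have nonzero product only when their total degree is well below average. Concentration of the degree then bounds the slice rank.

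The difficulty is to find a degree for $S_n$, which has no product structure and no large normal $p$-subgroup. We take the degree of a permutation to be the largest size of a union of $k$ increasing subsequences, where $k\approx0.43\sqrt n$. In characteristic 2, a nonzero triple product has mean degree at most $k^2+n/3$. A random permutation has degree about $k^2+0.3628\,n$. The gap between $1/3$ and $0.3628$ gives the theorems.

## 2. A degree on the group algebra of $S_n$

Let $\mathbb F$ have characteristic $p>0$. Permutations are composed as functions.

A *$k$-family* is a tuple $P=(P_1,\dots,P_k)$ of pairwise disjoint, possibly empty, subsets of $[n]$, called blocks. Put $|P|=\sum_i|P_i|$. Let $S_P\le S_n$ consist of the permutations that preserve each block and fix all other points. In $\mathbb F[S_n]$ define
$$P^+=\sum_{\pi\in S_P}\pi,\qquad P^-=\sum_{\pi\in S_P}\operatorname{sgn}(\pi)\,\pi .$$
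For $g\in S_n$ put $gP=(g(P_1),\dots,g(P_k))$. Then $g\cdot P^\pm=(gP)^\pm\cdot g$.

**Lemma 4.** Let $P,R$ be $k$-families, let $Q$ be an $\ell$-family, and let $f,g,h\in S_n$. If $f\cdot P^+\cdot g\cdot Q^-\cdot h\cdot R^+\ne0$, then
$$|P|+|Q|+|R|\le n+2k\ell+(p-1)k^2 .$$

*Proof.* The product equals $(fP)^+(fgQ)^-(fghR)^+\cdot fgh$. Translating a family does not change its size, so we may assume that $P^+Q^-R^+\neq0$.

Suppose that $P_i\cap Q_j$ contains two points, and let $s$ be their transposition. Decomposing $S_P$ and $S_Q$ into cosets of $\langle s\rangle$ gives $P^+=a(1+s)$ and $Q^-=(1-s)b$ for some $a,b\in\mathbb F[S_n]$. Then $P^+Q^-=0$, a contradiction. The same argument applies to $Q^-R^+$. Hence
$$|P_i\cap Q_j|\le1\quad\text{and}\quad |R_i\cap Q_j|\le1\qquad\text{for all }i,j.$$

Now expand the middle factor:
$$P^+Q^-R^+=\sum_{q\in S_Q}\operatorname{sgn}(q)\,P^+(qR)^+\,q .$$
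Some term is nonzero. So there is $q\in S_Q$ such that $T=qR$ satisfies $P^+T^+\ne0$. Since $q$ preserves every $Q_j$, we still have $|T_i\cap Q_j|\le1$.

Suppose that $P_i\cap T_j$ contains $p$ points. Let $c$ be the sum of the $p$ powers of a $p$-cycle on those points. Coset decompositions give $P^+=ac$ and $T^+=cb$ for some $a,b$. Since $c^2=pc=0$, we get $P^+T^+=0$, a contradiction. Hence $|P_i\cap T_j|\le p-1$ for all $i,j$.

Let $\bar P,\bar Q,\bar T\subseteq[n]$ be the unions of the blocks. We have shown that
$$|\bar P\cap\bar Q|\le k\ell,\qquad |\bar T\cap\bar Q|\le k\ell,\qquad|\bar P\cap\bar T|\le(p-1)k^2 .$$
Inclusion–exclusion gives $n\ge|P|+|Q|+|T|-2k\ell-(p-1)k^2$, and $|T|=|R|$. ∎

For $\sigma\in S_n$, let $L_k(\sigma)$ be the maximum of $|P|$ over all $k$-families $P$ such that $\sigma$ is increasing on each block. Choose a maximizing family $P(\sigma,k)$ and put
$$e^{\pm}_{\sigma,k}=\sigma\cdot P(\sigma,k)^{\pm}.$$

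**Lemma 5.** For each $k$ and each sign, $(e^\pm_{\sigma,k})_{\sigma\in S_n}$ is a basis of $\mathbb F[S_n]$.

*Proof.* Order permutations lexicographically by $(\sigma(1),\dots,\sigma(n))$. Let $1\ne\pi\in S_{P(\sigma,k)}$, and let $j$ be the least point moved by $\pi$. Then $\pi(j)>j$, and these two points lie in the same block. So $\sigma\pi$ agrees with $\sigma$ before $j$, and $\sigma\pi(j)>\sigma(j)$. Thus $e^\pm_{\sigma,k}$ is $\sigma$ plus a combination of later permutations, and the transition matrix is unitriangular. ∎

These bases are elementary relatives of Murphy's basis [Mur]. Lemmas 4 and 5 give three bases with the property
$$e^+_{\sigma,k}\,e^-_{\pi,\ell}\,e^+_{\rho,k}\ne0\ \Longrightarrow\ L_k(\sigma)+L_\ell(\pi)+L_k(\rho)\le n+2k\ell+(p-1)k^2. \tag{2}$$

## 3. The degree of a random permutation

In this section $\sigma$ is uniform in $S_n$.

**Lemma 6.** For all $k$, all real $\lambda$ and all $\delta>0$,
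$$\mathbb E\,e^{\lambda(\mathbb EL_k-L_k)}\le e^{\lambda^2n/8},\qquad \Pr(L_k\le\mathbb EL_k-\delta n)\le e^{-2\delta^2n}.$$

*Proof.* Realize $\sigma$ as the relative order of independent uniform variables $\xi_1,\dots,\xi_n\in[0,1]$. Changing one $\xi_j$ changes $L_k$ by at most $1$, because we can delete $j$ from an optimal family. The bounded differences inequality ([McD]; see [BLM, Theorem 6.2] and its proof) gives both estimates for any function with this property. ∎

For $0\le\theta\le\pi$ put
$$v(\theta)=\tfrac2\pi(\sin\theta-\theta\cos\theta),\qquad u(\theta)=v(\theta)+2\cos\theta=v(\pi-\theta).$$
Let $\Omega$ be the region bounded by the coordinate axes and the curve $(u(\theta),v(\theta))$. We use two classical theorems about the Robinson–Schensted shape $\mu=(\mu_1\ge\mu_2\ge\cdots)$ of $\sigma$.

* **Greene's theorem** [Gre]. We have $L_k(\sigma)=\mu_1+\dots+\mu_k$.
* **The limit shape theorem** of Logan–Shepp [LoS] and Vershik–Kerov [VK]. Draw row $j$ of $\mu$ as $[0,\mu_j]\times[j-1,j]$, and scale both axes by $n^{-1/2}$. The area of the symmetric difference between this diagram and $\Omega$ tends to $0$ in probability.

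**Lemma 7.** Fix $\theta\in(0,\pi)$ and let $k=\lceil v(\theta)\sqrt n\,\rceil$. Then $\mathbb EL_k/n\to s(\theta)$, where
$$s(\theta)=\frac{v(\theta)^2}{2}+\frac{\sin2\theta-2\theta\cos2\theta}{2\pi}.$$

*Proof.* By Greene's theorem, $L_k/n$ is the area of the scaled diagram below height $k/\sqrt n$. It lies in $[0,1]$, and it converges in probability to the area of $\Omega$ below height $v(\theta)$. So its mean has the same limit. Since $v'(\phi)=\frac2\pi\phi\sin\phi$, that area is
$$\int_0^\theta u(\phi)v'(\phi)\,d\phi=\frac{v(\theta)^2}2+\frac2\pi\int_0^\theta\phi\sin2\phi\,d\phi=s(\theta).\qquad∎$$

## 4. Weighted bases

This section puts the instability method in a form that bounds $W$ directly. Let $\tau:\mathbb F[G]\to\mathbb F$ be the coefficient of the identity. The trilinear form $\tau(xyz)$ extends $1_{xyz=1}$.

Slice rank is unchanged by a change of basis in each variable. So, given three bases, $\operatorname{sr}_{\mathbb F}(G)$ is at most the number of marked basis elements whenever every basis triple with $\tau\neq0$ contains a marked element.

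A *weighted basis* of $\mathbb F_2[G]$ is a basis $(e_\alpha)$ together with real numbers $w_\alpha>0$ such that
$$\tau(e_\alpha e_\beta e_\gamma)\ne0\ \Longrightarrow\ w_\alpha w_\beta w_\gamma\ge1 .$$
Let $\Phi(G)$ be the infimum of $\sum_\alpha w_\alpha$ over all weighted bases.

**Proposition 8.** Let $G$ and $H$ be finite groups.

1. $\operatorname{sr}_{\mathbb F_2}(G)\le3\Phi(G)$.
2. $\Phi(G\times H)\le\Phi(G)\Phi(H)$.
3. If $|G|$ is even, then $\Phi(G)<|G|$.
4. If $H\le G$, then $\Phi(H)\le\Phi(G)$.
5. Every STPP construction in $G$ has $W\le\Phi(G)$.

Part 3 is essentially due to Sawin [Saw]. The elimination argument for part 5 follows [ST] and the second proof of [BCCGNSU, Lemma 4.7].

*Proof.* **Part 1.** Every basis triple with $\tau\ne0$ contains an element of weight at least $1$. There are at most $\sum w_\alpha$ such elements in each of the three positions.

**Part 2.** Take the tensor product of two weighted bases and multiply the weights.

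**Part 3.** Let $\operatorname{aug}:\mathbb F_2[G]\to\mathbb F_2$ be the sum of coefficients, and let $\nu=\sum_{g\in G}g$. Then $\operatorname{aug}(\nu)=0$ and $\nu f=f\nu=\operatorname{aug}(f)\nu$ for all $f$. Extend $\nu$ to a basis of $\ker(\operatorname{aug})$, and add the identity to get a basis of $\mathbb F_2[G]$.

Give $\nu$ weight $9/16$, the identity weight $4/3$, and every other basis element weight $1$. A triple product of basis elements that involves $\nu$ vanishes unless both other factors are the identity. In that case the weights multiply to $1$. So this is a weighted basis, and its total weight is $|G|-5/48$.

For the last two parts, fix a weighted basis and order it by nondecreasing weight. For $f\ne0$, call the last basis element in the expansion of $f$ its *leader*, and let $w(f)$ be the weight of the leader. By trilinearity,
$$\tau(fgh)\ne0\ \Longrightarrow\ w(f)w(g)w(h)\ge1. \tag{3}$$
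Given linearly independent $f_1,\dots,f_r$, Gaussian elimination produces elements
$$\tilde f_j\in f_j+\operatorname{span}(f_1,\dots,f_{j-1})$$
with distinct leaders. In particular,
$$\sum_jw(\tilde f_j)\le\sum_\alpha w_\alpha. \tag{4}$$

**Part 4.** Apply the elimination to the elements of $H$. By (3), the result is a weighted basis of $\mathbb F_2[H]$. Now use (4).

**Part 5.** Put $X_i=A_iB_i^{-1}$, $Y_i=B_iC_i^{-1}$ and $Z_i=C_iA_i^{-1}$, with unions $X,Y,Z$.

An element $ab^{-1}\in X_i$ determines $(i,a,b)$. Indeed, suppose it equals $a_1b_1^{-1}$ with $(a_1,b_1)\in A_j\times B_j$. Choose $c\in C_j$ and apply the STPP to $(ab^{-1})(b_1c^{-1})(ca_1^{-1})=1$. The same holds in $Y$ and $Z$. By the STPP, the solutions of $xyz=1$ in $X\times Y\times Z$ are exactly
$$(ab^{-1},\,bc^{-1},\,ca^{-1}),\qquad(a,b,c)\in A_i\times B_i\times C_i. \tag{5}$$

Choose real numbers $r_{i,a},r'_{i,b},r''_{i,c}$ that are linearly independent over $\mathbb Q$. Give the three entries of (5) the heights
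$$r_{i,a}-r'_{i,b},\qquad r'_{i,b}-r''_{i,c},\qquad r''_{i,c}-r_{i,a}.$$
This defines an injective height function on each of $X,Y,Z$, and every solution has total height $0$.

List each of $X,Y,Z$ by increasing height and apply the elimination. Let $(x,y,z)$ be a solution. In the expansion of $\tilde x\tilde y\tilde z$, every triple other than $(x,y,z)$ has negative total height, so it is not a solution. Hence $\tau(\tilde x\tilde y\tilde z)=1$, and (3) gives
$$w(\tilde x)w(\tilde y)w(\tilde z)\ge1.$$

Fix $i$ and multiply these inequalities over all $(a,b,c)\in A_i\times B_i\times C_i$. Each element of $X_i$ occurs equally often, and likewise for $Y_i$ and $Z_i$. So the geometric means of the weights on $X_i$, $Y_i$ and $Z_i$ have product at least $1$.

Let $U_i=\sum_{x\in X_i}w(\tilde x)$, and define $U_i'$ and $U_i''$ in the same way from $Y_i$ and $Z_i$. The AM–GM inequality gives
$$U_iU_i'U_i''\ge|X_i||Y_i||Z_i|=(|A_i||B_i||C_i|)^2 .$$
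A second use of AM–GM, followed by (4), gives
$$W\le\sum_i\frac{U_i+U_i'+U_i''}{3}\le\sum_\alpha w_\alpha.\qquad∎$$

## 5. Proofs of Theorems 1 and 3

**Proposition 9.** For sufficiently large $n$ and $G\in\{S_n,\mathrm{Alt}_n\}$, we have $\Phi(G)\le\frac13e^{-n/600}|G|$.

*Proof.* Take $\theta=1.35$, $k=\lceil v(\theta)\sqrt n\,\rceil$, $m=k^2+n/3$ and $\delta=0.029$. Direct evaluation gives
$$v(\theta)=0.43294\ldots,\qquad\frac{\sin2\theta-2\theta\cos2\theta}{2\pi}=0.45651\ldots,$$
and
$$s(\theta)-v(\theta)^2=0.36279\ldots>\tfrac13+\delta .$$
By Lemma 7, $\mathbb EL_k\ge m+\delta n$ for large $n$.

Over $\mathbb F_2$ we have $e^+_{\sigma,k}=e^-_{\sigma,k}$. Give this element the weight
$$w_\sigma=\exp\big(4\delta\,(m-L_k(\sigma))\big).$$
Apply (2) with $p=2$ and $\ell=k$. A nonzero triple product has total degree at most $n+3k^2=3m$, so its weights multiply to at least $1$. Thus we have a weighted basis. Lemma 6 with $\lambda=4\delta$ gives
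$$\frac{\Phi(S_n)}{n!}\le\mathbb E\,w_\sigma\le e^{-4\delta^2n}\,e^{2\delta^2n}=e^{-0.001682\,n}.$$
Finally, $\Phi(\mathrm{Alt}_n)\le\Phi(S_n)$ by Proposition 8(4). Since $0.001682>1/600$, constant factors are absorbed for large $n$. ∎

**Proof of Theorem 1(a).** Combine Propositions 8(1) and 9. ∎

**Proof of Theorem 3.** Suppose $A$ has no such solution. Then the triples $(a,a,a^{-2})$, for $a\in A$, form a multiplicative matching of size $|A|$. This contradicts Theorem 1(a). ∎

**Proof of Theorem 1(b).** For small $\theta>0$ write $u=u(\theta)$ and $v=v(\theta)$, and put
$$\Delta=2s(\theta)+s(\pi-\theta)-1-2uv-(p-1)v^2 .$$
Since $u-v=2\cos\theta$, we have
$$s(\theta)+s(\pi-\theta)=\frac{u^2+v^2}2-\cos2\theta=uv+1 .$$
Hence $\Delta=s(\theta)-uv-(p-1)v^2$. Taylor expansion gives $v^2=O(\theta^6)$ and
$$s(\theta)=\frac1\pi\Big(\frac{4\theta^3}3-\frac{8\theta^5}{15}\Big)+O(\theta^6),\qquad uv=\frac1\pi\Big(\frac{4\theta^3}3-\frac{12\theta^5}{15}\Big)+O(\theta^6).$$
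So $\Delta=\frac4{15\pi}\theta^5+O_p(\theta^6)$. Fix $\theta$ small enough that $\Delta>0$.

Put $\delta=\Delta/4$, $k=\lceil v\sqrt n\,\rceil$ and $\ell=\lceil u\sqrt n\,\rceil$. By Lemma 7, applied at $\theta$ and at $\pi-\theta$, for large $n$ we have
$$2\,\mathbb EL_k+\mathbb EL_\ell\ge n+2k\ell+(p-1)k^2+3\delta n .$$
So in every nonzero product in (2), one of the three degrees is at least $\delta n$ below its mean. By Lemma 6, each of the three bases has at most $e^{-2\delta^2n}\,n!$ such elements. Therefore $\operatorname{sr}_{\mathbb F_p}(S_n)\le3e^{-2\delta^2n}\,n!$, and we may take $c_p=\delta^2$. ∎

## 6. Proof of Theorem 2

Let $\kappa(G)$ be the number of conjugacy classes of $G$. The next lemma is a standard convexity argument; compare [BCGPU, proof of Corollary 3.4].

**Lemma 10.** Let $0<\eta\le1$. If an STPP construction has $W\le|G|\,\kappa(G)^{-\eta}$, then (1) holds for every $t\ge2$ with $(1-\eta)t\le2$.

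*Proof.* Write $\kappa=\kappa(G)$. Since $t/2\ge1$, the left side of (1) is at most $W^{t/2}\le|G|^{t/2}\kappa^{-\eta t/2}$. Since $\sum\chi(1)^2=|G|$, convexity shows that the right side is at least $|G|^{t/2}\kappa^{1-t/2}$. The condition on $t$ says that $-\eta t/2\le1-t/2$. ∎

**Part (a).** Combine Propositions 8(5) and 9.

**Part (b).** Consider the inequality
$$\Phi(G)\le|G|\,\kappa(G)^{-\eta}. \tag{6}$$
For fixed $\eta$ it passes to direct products, by Proposition 8(2) and the multiplicativity of $\kappa$.

The number of partitions of $n$ is $e^{O(\sqrt n)}$, and $\kappa(\mathrm{Alt}_n)\le2\kappa(S_n)$. So Proposition 9 gives (6) with $\eta=1$ for $S_n$ and $\mathrm{Alt}_n$ when $n\ge n_0$, for a suitable $n_0$. Now apply Proposition 8(5) and Lemma 10.

**Part (c), direct products.** Only finitely many permitted factors have degree below $n_0$, and they all have even order. By Proposition 8(3), a single $\eta\in(0,1)$ makes (6) hold for every permitted factor. It then holds for all their products, and Lemma 10 applies.

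**Part (c), simple groups.** The alternating groups have just been treated. Any finite list of nonabelian simple groups is handled by Proposition 8(3), since these groups have even order. By the classification of finite simple groups, it remains to treat all but finitely many simple groups of Lie type. For these we repeat the argument of [BCGPU], with an STPP construction in place of a single triple.

Let $d$ be the least degree of a nontrivial complex irreducible representation of $G$. We use two known facts.

* For $X,Y,Z\subseteq G$ and $V=|X||Y||Z|$, the number of solutions of $xyz=1$ in $X\times Y\times Z$ is at least $V/|G|-(V|G|/d)^{1/2}$. This is Gowers's mixing inequality [Gow].
* There is an absolute constant $c>0$ such that $d\ge c\,\kappa(G)$ for simple groups of Lie type. In rank $r$ with field parameter $q$, one has $d\gg q^r$ by [LaS] and $\kappa(G)\ll q^r$ by [FG]; see [BCGPU, §3.1].

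Take $X,Y,Z$ as in the proof of Proposition 8(5). By (5) and Cauchy–Schwarz, the number of solutions is
$$\sum_i(|X_i||Y_i||Z_i|)^{1/2}\le V^{1/2}.$$
The mixing inequality therefore gives
$$V^{1/2}\le|G|\big(1+(|G|/d)^{1/2}\big)\le2|G|^{3/2}d^{-1/2}.$$
By Hölder's inequality,
$$W=\sum_i(|X_i||Y_i||Z_i|)^{1/3}\le V^{1/3}\le|G|\,(4/d)^{1/3}.$$

If $d\ge16/c$, then $d^2\ge16\kappa(G)$. Hence $W\le|G|\,\kappa(G)^{-1/6}$, and Lemma 10 applies. If $d<16/c$, then $\kappa(G)<16/c^2$. By Landau's theorem, only finitely many finite groups have so few conjugacy classes. ∎

## 7. Sharpness and scope

The following lower bound combines the constructions of Cohn–Umans, Behrend and Ruzsa–Szemerédi. We include it to show that the exponential order in Theorem 1 is correct.

**Proposition 11.** $M(S_n)\ge(2e^{-2}-o(1))^n\,n!$.

*Proof.* Let $r$ be the largest integer with $r(r+1)/2\le n$. The triangle construction of [CU] gives a TPP triple in $S_n$ consisting of three subgroups of order $N=\prod_{j\le r}j!$. Write their elements as $a_j,b_j,c_j$ for $1\le j\le N$. By Stirling's formula,
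$$\log N^2=n\log(2n)-3n+O(\sqrt n\log n),$$
so $N^2=(2e^{-2})^n\,n!\,e^{o(n)}$.

By [Beh], there is a set $E$ of integers in $[1,N/3]$ with no nontrivial three-term progression and with $|E|\ge Ne^{-O(\sqrt{\log N})}$. As in [RS], consider the triples
$$\big(a_jb_{j+d}^{-1},\ b_{j+d}c_{j+2d}^{-1},\ c_{j+2d}a_j^{-1}\big),\qquad1\le j\le N/3,\quad d\in E .$$
Suppose the first, second and third entries with parameters $(j_1,d_1)$, $(j_2,d_2)$ and $(j_3,d_3)$ multiply to $1$. The TPP gives
$$j_1=j_3,\qquad j_1+d_1=j_2+d_2,\qquad j_2+2d_2=j_3+2d_3.$$
Hence $d_1+d_2=2d_3$. So the $d_i$ are equal, and then the $j_i$ are equal. The triples thus form a matching of size $N^2e^{-o(n)}$. ∎

We have not optimized the constant $1/600$ or computed $n_0$ and $\varepsilon$, and we do not claim that Theorem 3 is sharp. Theorem 2 concerns inequality (1) for the listed host groups. It does not cover abelian groups of unbounded exponent, the wreath products of [CKSU], or products of groups of Lie type.
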